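\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ep}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}

\title{Exact minimax risk and asymptotic efficiency in log-concave density estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Consider $n$ independent observations from a log-concave density on $\R^d$. We prove that the minimax squared Hellinger risk is asymptotic to a constant multiple of $n^{-4/5}$ when $d=1$, of $n^{-2/3}(\log n)^{1/3}$ when $d=2$, and of $n^{-2/(d+1)}$ when $d\geq 3$. This follows from a local asymptotic minimax theorem that holds at every log-concave density, with no regularity conditions. Up to a factor depending only on $d$, the local constant is an explicit affine invariant, and a single estimator attains it at all densities. Sharp inequalities for this invariant identify the least favourable densities: they are the affine images of a multiple of $\cos^{3/2}$ when $d=1$, and the uniform densities on ellipsoids when $d\geq2$. Finally, we show that when $d\geq 3$ the log-concave maximum likelihood estimator is not asymptotically minimax.

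\bigskip
\noindent{\bf Keywords:} Affine surface area, asymptotic efficiency, least favourable density, local asymptotic minimax risk, log-concavity, maximum likelihood estimation
\end{abstract}

\section{Introduction}
\label{Sec:Intro}

Let $\cF_d$ be the class of upper semi-continuous log-concave densities on $\R^d$. \citet{CSS} showed that the likelihood of a sample $X_1,\ldots,X_n$ has a unique maximiser $\hat f_n$ over $\cF_d$, supported on the convex hull $C_n$ of the data, and they gave an algorithm for computing it. In their simulations this tuning-free estimator often beat kernel estimators with oracle bandwidths. They left its theoretical performance for future work.

Much of that work has used the loss $h^2(f,g)=\int(\sqrt f-\sqrt g)^2$ and the minimax risk
\[
R_n(\cG)=\inf_{\tilde f_n}\sup_{f\in\cG}\E_f h^2(\tilde f_n,f),
\]
where estimators may be any non-negative integrable functions. \citet{DW} obtained the rate $n^{-4/5}$ for $\hat f_n$ when $d=1$. \citet{KS} proved that $R_n(\cF_d)$ is at least of order $n^{-4/5}$ for $d=1$ and $n^{-2/(d+1)}$ for $d\geq2$. They showed that $\hat f_n$ attains these orders for $d\leq 3$, up to a factor $\log n$ when $d=2,3$, and their entropy bound is sharp when $d=3$. \citet{KDR} extended the upper bound $n^{-2/(d+1)}\log n$ to all $d\geq4$.

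Rates do not say how the difficulty of the problem depends on the density, or whether maximum likelihood makes full use of the data. In parametric models these questions are answered by the H\'ajek--Le Cam theory of local asymptotic minimaxity. In this paper we develop such a theory for $\cF_d$. Put
\[
\rho_n=\begin{cases} n^{-4/5} & d=1\\ n^{-2/3}(\log n)^{1/3} & d=2\\ n^{-2/(d+1)} & d\geq3.\end{cases}
\]
In Section~\ref{Sec:Omega} we introduce an affine invariant $\Omega(f)$, and find its maximum $\Omega_d^*$ and all its maximisers. In Section~\ref{Sec:Main} we show that the minimax risk in a small neighbourhood of any $f\in\cF_d$ is asymptotically $c_d\Omega(f)\rho_n$, that one estimator attains this bound at every $f$, and that
\[
R_n(\cF_d)=\{1+o(1)\}\,c_d\,\Omega_d^*\,\rho_n .
\]
The constant $c_d$ is characterised in Section~\ref{Sec:Constants} by a model problem; we do not have it in closed form. In Section~\ref{Sec:MLE} we prove that $\hat f_n$ misses the bound when $d\geq3$.

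Three features of the problem shape the proofs. First, the support is unknown, and for $d\geq 2$ the risk concentrates near its boundary. For $d\geq3$ the relevant cells contain only a bounded number of observations, so no Gaussian approximation is available. Second, the least favourable priors are unknown, so they must be moved from one part of the space to another in a way that preserves log-concavity and reveals no extra information. We do this with maps that are affine in the density, which a statistician can imitate by deleting and adding observations. Third, when $d=2$ the risk is spread over about $\log n$ scales, which must be summed without losing a constant.

The prototypes of exact minimax asymptotics are the theorems of \citet{Pinsker} and \citet{EP} for ellipsoids in Hilbert space, where linear estimators suffice. Constants defined through minimax Bayes problems appear in \citet{DJ}. We know of no published result of this kind for log-concave densities. Tiling a convex boundary with copies of a paraboloid is a standard idea in polytopal approximation \citep{Gruber}. Our entropy estimates build on \citet{GW} and on the level set decompositions of \citet{KS} and \citet{KDR}. The use of mutual information to compare estimation errors in different channels follows \citet{GSV} and \citet{DAM}.

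Section~\ref{Sec:Discussion} lists what remains open. Appendix~\ref{Sec:Glossary} states the known results that we use, and Appendix~\ref{Sec:Proofs} contains the proofs. We write $|\cdot|$ for Lebesgue measure, $\sigma$ for surface measure and $\|\cdot\|$ for the Euclidean norm, and we set
\[
a=\frac{d-1}{d+1},\qquad b=\frac{d}{d+4}.
\]
Constants $C$ may change from line to line and never depend on $n$. In expressions such as $C\ep$ they do not depend on $\ep$.

\section{An affine invariant: examples and extremal properties}
\label{Sec:Omega}

For $f\in\cF_d$, let $K$ be the closure of $\{f>0\}$ and let $\kappa$ be the Gauss curvature of $\partial K$. Define
\[
\Omega(f)=\begin{cases}\displaystyle\int_K f^{1/5}\,|(\log f)''|^{2/5}\,dx & d=1\\[3mm]
\displaystyle\int_{\partial K} f^{(d-1)/(d+1)}\,\kappa^{1/(d+1)}\,d\sigma & d\geq2.\end{cases}
\]
Both $(\log f)''$ and $\kappa$ exist almost everywhere by Alexandrov's theorem.

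When $d=1$, every normal density has $\Omega(f)\approx4.66$, while uniform and Laplace densities have $\Omega(f)=0$. When $d\geq2$, $\Omega(f)$ is a weighted affine surface area, of the kind that arises for random polytopes \citep{BFH,BLW}. It is positive for a normal density truncated to a ball. It vanishes if $K$ is a polyhedron or if $f$ is continuous on $\R^d$.

\begin{prop}
\label{Prop:Iso}
Let $f\in\cF_d$.
\begin{enumerate}
\item[(a)] If $d=1$, then $\Omega(f)\leq\Omega_1^*=(27/4)^{1/5}\,\mathrm{Beta}(\tfrac12,\tfrac14)^{4/5}\approx5.52$. Equality holds if and only if $f$ is an affine image of $f_*(x)\propto\cos^{3/2}(x)\one_{\{|x|\leq\pi/2\}}$.
\item[(b)] If $d\geq2$, then $\Omega(f)\leq\Omega_d^*=d\,|B_d|^{2/(d+1)}$, where $B_d$ is the unit ball. Equality holds if and only if $f$ is uniform on an ellipsoid.
\end{enumerate}
\end{prop}

For uniform densities, part~(b) is the classical affine isoperimetric inequality. As in that case \citep{Lutwak}, we combine H\"older's inequality with the Blaschke--Santal\'o inequality. The additional step is a projective transformation, chosen according to $f$, that makes the mode coincide with the Santal\'o point. In quantile coordinates, part~(a) becomes an extremal eigenvalue problem of a known type \citep{EK}.

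\section{Exact minimax risk and existence of an efficient estimator}
\label{Sec:Main}

Let $\cB(f,\delta)=\{g\in\cF_d:h(f,g)\leq\delta\}$.

\begin{thm}
\label{Thm:Main}
For every $d\geq1$ there is $c_d\in(0,\infty)$ such that the following hold.
\begin{enumerate}
\item[(a)] For every $f\in\cF_d$,
\[
\lim_{\delta\downarrow0}\liminf_{n\to\infty}\frac{R_n(\cB(f,\delta))}{\rho_n}=\lim_{\delta\downarrow0}\limsup_{n\to\infty}\frac{R_n(\cB(f,\delta))}{\rho_n}=c_d\,\Omega(f).
\]
\item[(b)] There are estimators $f_n^\star$, whose values are probability densities, such that for every $f\in\cF_d$,
\[
\lim_{\delta\downarrow0}\limsup_{n\to\infty}\sup_{g\in\cB(f,\delta)}\frac{\E_g h^2(f^\star_n,g)}{\rho_n}=c_d\,\Omega(f).
\]
\item[(c)] Both $R_n(\cF_d)/\rho_n$ and $\sup_{f\in\cF_d}\E_fh^2(f_n^\star,f)/\rho_n$ converge to $c_d\,\Omega_d^*$.
\end{enumerate}
\end{thm}

Thus arbitrarily small neighbourhoods of $f$ are asymptotically as hard as the whole class precisely when $f$ is one of the maximisers in Proposition~\ref{Prop:Iso}.

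\medskip
\noindent\textsc{First Part of Proof}. We work with Poisson processes, for which observations in disjoint regions are independent. Let $\cL$ be the set of integrable, upper semi-continuous log-concave functions, with the $L_1$ topology. For a class $\cG$ of intensities and $S\subseteq\R^d$, put
\[
M(\cG;S)=\inf_{\hat g}\sup_{\lambda\in\cG}\E_\lambda\int_S(\hat g-\sqrt\lambda)^2,\qquad M(\cG)=M(\cG;\R^d),
\]
where $\hat g$ is computed from a Poisson process with intensity $\lambda$. This risk is subadditive in $S$, and it is unchanged if the process and $S$ are moved by an invertible affine map. Define
\[
G(N)=M\bigl(\{\lambda\in\cL:\textstyle\int\lambda\leq N\}\bigr).
\]
Restriction to a convex set preserves log-concavity. Hence $M(\cG;D)\leq G(N)$ if $\cG\subseteq\cL$, $D$ is convex and $\int_D\lambda\leq N$ for all $\lambda\in\cG$.

Let $\varphi(N)$ equal $N^{1/5}$, $\{N\log(e+N)\}^{1/3}$ or $N^a$ according as $d=1$, $d=2$ or $d\geq3$, so that $\varphi(n)\sim n\rho_n$. With $U$ ranging over the neighbourhoods of $f$ in $\cL$, put
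\[
\Lambda^+(f)=\inf_U\limsup_{n\to\infty}\frac{M(nU)}{\varphi(n)},\qquad \Lambda^-(f)=\inf_U\liminf_{n\to\infty}\frac{M(nU)}{\varphi(n)}.
\]
In Appendix~\ref{Sec:Proofs} we deduce the theorem from the following statements, and then prove them:
\begin{enumerate}
\item[(i)] $G(N)\leq C\varphi(N)$ for all $N>0$;
\item[(ii)] $\Lambda^+(f)\leq c_d\Omega(f)$ for all $f\in\cF_d$;
\item[(iii)] $\Lambda^-(f)\geq c_d\Omega(f)$ for all $f\in\cF_d$.
\end{enumerate}

\section{Identification of the constants}
\label{Sec:Constants}

\subsection{The interior problem}
For $d\leq2$ let $Q=[-1/2,1/2]^d$, and let $\cQ(N,\omega,\delta)$ consist of the intensities $Ne^{-\omega v}\one_Q$ with $v$ convex and $\sup_Q|v(x)-\|x\|^2/2|\leq\delta$. Define
\[
\gamma_d=\lim_{\delta\downarrow0}\ \limsup_{\omega\to0,\ N\omega^2\to\infty}\frac{M(\cQ(N,\omega,\delta))}{(N\omega^2)^b}.
\]
The constant in the univariate case is $c_1=\gamma_1$.

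\subsection{The boundary problem}
For $d\geq2$ write $x=(y,z)\in\R^{d-1}\times\R$, and let
\[
P=\{(y,z):\|y\|^2/2\leq z\leq1\},\qquad p=|\{y:\|y\|^2\leq2\}|.
\]
Let $\cP_\delta$ consist of those $g\in\cL$ that vanish for $z>1$ and satisfy $\int|g-\one_P|\leq\delta$. Put
\[
r(N,\delta)=M(N\cP_\delta),\qquad \beta^+=\lim_{\delta\downarrow0}\limsup_{N\to\infty}\frac{r(N,\delta)}{p\,\varphi(N)},
\]
and define $\beta^-$ in the same way with $\liminf$.

\begin{prop}
\label{Prop:Beta}
For every $d\geq2$ we have $\beta^+=\beta^-<\infty$. When $d=2$ the common value is $(8/3)^{1/3}\gamma_2$.
\end{prop}

For $d\geq 2$, the constant $c_d$ is this common value.

\section{Inefficiency of the maximum likelihood estimator}
\label{Sec:MLE}

\citet{CSS} suggested that the smallness of $C_n$ handicaps $\hat f_n$ in small samples. For $d\geq3$ this handicap persists in the leading term of the minimax risk.

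\begin{thm}
\label{Thm:MLE}
Let $d\geq3$, and let $f\in\cF_d$ satisfy $\Omega(f)>0$. There is $\eta>0$ such that, for every $\delta>0$ and all estimators $\tilde f_n$ that vanish outside $C_n$,
\[
\liminf_{n\to\infty}\sup_{g\in\cB(f,\delta)}\frac{\E_gh^2(\tilde f_n,g)}{\rho_n}\geq c_d\,\Omega(f)+\eta.
\]
In particular, $\liminf_n\sup_{f\in\cF_d}\E_fh^2(\hat f_n,f)/R_n(\cF_d)>1$.
\end{thm}

The proof does not need the value of $c_d$. It shows that any prior with Bayes risk of order $\rho_n$ leaves mass of order $\rho_n$ outside $C_n$, and that the Bayes estimator recovers a fixed fraction of the resulting loss.

\section{Concluding discussion}
\label{Sec:Discussion}

We have determined the first-order minimax risk of log-concave density estimation in every dimension, both locally and globally, in terms of one number $c_d$. The following questions are not settled here.
\begin{enumerate}
\item[(i)] What is the numerical value of $c_d$?
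\item[(ii)] Is there a practical efficient estimator? Ours is assembled from locally minimax rules, and we make no claim about computing it.
\item[(iii)] Is $\hat f_n$ efficient when $d\leq2$?
\item[(iv)] What is the exact local risk when $\Omega(f)=0$, as for multivariate normal densities? Theorem~\ref{Thm:Main} says only that it is negligible on the scale $\rho_n$.
\end{enumerate}

\appendix
\section{Glossary of terms and results from convex geometry and statistical theory}
\label{Sec:Glossary}

A general reference for the convex geometry is \citet{Schneider}. \emph{Entropy} means the logarithm of the size of a net, or of a set of brackets. Partitions are understood up to null sets.

\begin{description}
\item[(A1)] If $f_k\to f$ in $\cL$ and $\int f>0$, then $\log f_k\to\log f$ uniformly on compact subsets of the interior of the support of $f$. For large $k$, the $f_k$ have a common \emph{envelope} $e^{A-\|x\|/A}$. The class $\cC$ of $f\in\cF_d$ with mean in $B_d$ and covariance eigenvalues in $[1/2,2]$ is compact and has such an envelope \citep{CS,KS}.

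\item[(A2)] A finite convex function has a second-order expansion almost everywhere. If convex functions converge uniformly to a smooth limit, then their subgradients converge locally uniformly. The vectors that are subgradients of a convex function at more than one point form a null set. We use Vitali's covering theorem in the form that lets the eccentricity of the covering sets depend on the point.

\item[(A3)] For $t>0$ there are at most $\exp(Ct^{-(d-1)/2})$ pairs of convex sets $K'\subseteq K''\subseteq[0,1]^d$ with $|K''\setminus K'|\leq t$, such that every convex $K\subseteq[0,1]^d$ lies between the members of a pair \citep{Bron}. The convex functions bounded by 1 on a convex body $K\subseteq[0,1]^d$ have $L_2$ bracketing entropy at most $C\ep^{-d/2}$ if $K$ is a polytope with a bounded number of vertices. If $d\geq3$ they have $L_2$ bracketing entropy at most $C\ep^{-(d-1)}$, uniformly in $K$ \citep{GW}.

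\item[(A4)] For a convex body $K$ let $m_K(x)=|K\cap(2x-K)|$. Then $|\{x\in K:m_K(x)\leq t\}|\leq C|K|^at^{1-a}$. Each $x\in K$ lies in a closed half-space $H$ with $|K\cap H|\leq Cm_K(x)$ \citep{BL}.

\item[(A5)] Write $K^\circ$ for the polar of $K$. If $K$ is a convex body with centroid 0, then $|K||K^\circ|\leq|B_d|^2$, with equality only for ellipsoids (the Blaschke--Santal\'o inequality).

\item[(A6)] A prior $\pi$ on intensities has Bayes risk $B(\pi;S)=\E\int_S\Var(\sqrt\lambda\mid\text{data})$. For a class $\cG$ bounded in $L_1$, the risk $M(\cG)$ is the supremum of $B(\pi;\R^d)$ over finitely supported priors on $\cG$, and likewise for $R_n$ \citep{LeCam}. Let $0\leq\alpha\leq1$ and $\alpha'\geq0$ be known functions. A process with intensity $\alpha\lambda+\alpha'$ can be generated from one with intensity $\lambda$ by thinning and superposition. We call it a \emph{degradation}; passing to it cannot reduce the expected posterior variance of any function of $\lambda$.

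\item[(A7)] Given densities $g_j$ and weights $w_j$ with $\sum_je^{-w_j}\leq1$, some estimator has risk at most $C\inf_j\{h^2(f,g_j)+(1+w_j)/n\}$ at every density $f$. The same holds for Poisson intensities, with $n=1$ \citep{Birge06,Birge07}.

\item[(A8)] Let $\lambda$ have a finitely supported prior, let $Y_t$ be a Poisson process with intensity $t\lambda$, and let $\bar\lambda_t=\E(\lambda\mid Y_t)$. The mutual information satisfies
\[
I(\lambda;Y_t)=\int_0^t\E\int\Bigl(\lambda\log\frac{\lambda}{\bar\lambda_s}-\lambda+\bar\lambda_s\Bigr)dx\,ds,
\]
and it is concave in $t$ \citep{LS,GSV,AW}. We also apply this conditionally on other observations.
\end{description}

\section{Proofs}
\label{Sec:Proofs}

\subsection{Proof of Proposition~\ref{Prop:Iso}}

(a) Let $F$ be the distribution function and let $I=f\circ F^{-1}$ on $(0,1)$. Then $I'=(\log f)'\circ F^{-1}$, so $I$ is positive and concave. With $V=-I''/I$ we have $\Omega(f)=\int_0^1V^{2/5}$. For smooth $\psi$ with compact support in $(0,1)$, integration by parts gives
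\begin{equation}
\label{Eq:Picone}
\int V\psi^2\leq\int\frac{\psi^2}{I}\,d(-I')=\int\psi'^2-\int\Bigl(\psi'-\psi\frac{I'}{I}\Bigr)^2 .
\end{equation}
Let $I_*$ and $V_*$ correspond to $f_*$. Then $V_*\propto I_*^{-10/3}$, and $I_*$ vanishes like the power $3/5$ at the endpoints, so $I_*\in H_0^1(0,1)$. By Fatou's lemma, the inequality between the outer terms of \eqref{Eq:Picone} extends to $\psi=I_*$. H\"older's inequality now gives
\[
\Omega(f)\leq\Bigl(\int VI_*^2\Bigr)^{2/5}\Bigl(\int I_*^{-4/3}\Bigr)^{3/5}\leq\Bigl(\int I_*'^2\Bigr)^{2/5}\Bigl(\int I_*^{-4/3}\Bigr)^{3/5}.
\]
Both steps are equalities for $f=f_*$. Conversely, equality forces $I'/I=I_*'/I_*$, so $f$ is an affine image of $f_*$. The value of $\Omega(f_*)$ follows from $\int\cos^{-1/2}=3\int\cos^{3/2}=\mathrm{Beta}(\frac12,\frac14)$, where the integrals are over $(-\pi/2,\pi/2)$.

\medskip
(b) If $K$ contains a line then $\Omega(f)=0$, so suppose that it does not. For $x$ in the interior of $K$, the volume $V(x)=|(K-x)^\circ|$ tends to infinity at $\partial K$ and is at least a constant multiple of $(1+\|x\|)^{-d}$. Hence $V/f$ has an interior minimum, which we take to be at the origin. Let $\xi$ be the centroid of $K^\circ$. We have $V(x)=\int_{K^\circ}(1-\langle x,y\rangle)^{-(d+1)}dy$ \citep[cf.][]{MW}, so $(d+1)\xi$ is a supergradient of $\log f$ at 0.

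Put $\ell(x)=1-\langle\xi,x\rangle$, which is positive on $K$. The function $f\ell^{d+1}$ is log-concave with a maximum at 0, so it is non-increasing along rays from 0. The map $x\mapsto x/\ell(x)$ has Jacobian $\ell^{-(d+1)}$ and sends $K$ into $(K^\circ-\xi)^\circ$. Let $\nu(x)$ be the outer unit normal and let $k(x)=\langle x,\nu(x)\rangle$. Polar integration, together with $\int_0^1t^{d-1}\ell(tx)^{-(d+1)}dt=\ell(x)^{-d}/d$, gives
\begin{equation}
\label{Eq:Two}
\int_{\partial K}f\ell k\,d\sigma\leq d\int f=d,\qquad\int_{\partial K}\ell^{-d}k\,d\sigma\leq d\int_K\ell^{-(d+1)}\leq d\,|(K^\circ-\xi)^\circ|.
\end{equation}
The Gauss map is injective on $\{\kappa>0\}$, with Jacobian $\kappa$. The point $y=\nu/k$ lies on $\partial K^\circ$, with outer normal $\nu^\circ=x/\|x\|$. There $\langle y,\nu^\circ\rangle\,d\sigma(y)=k^{-d}d\nu$ and $\ell(x)\langle y,\nu^\circ\rangle=\langle y-\xi,\nu^\circ\rangle$. The area formula therefore gives
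\[
\int_{\partial K}\ell k^{-d}\kappa\,d\sigma\leq\int_{\partial K^\circ}\langle y-\xi,\nu^\circ\rangle\,d\sigma=d\,|K^\circ|.
\]
Since $f^{d-1}\kappa=(f\ell k)^{d-1}(\ell^{-d}k)(\ell k^{-d}\kappa)$, H\"older's inequality and (A5) yield
\[
\Omega(f)\leq d\,\{|K^\circ|\,|(K^\circ-\xi)^\circ|\}^{1/(d+1)}\leq\Omega_d^*.
\]
Equality throughout \eqref{Eq:Two} forces $f=f(0)\ell^{-(d+1)}$ almost everywhere on $K$, and this function is log-concave only if $\xi=0$. So equality in (b) implies that $f$ is uniform and, by (A5), that $K$ is an ellipsoid. The converse is a direct calculation. \hfill$\Box$

\subsection{Deduction of Theorem~\ref{Thm:Main} from (i)--(iii)}

We first compare the two sampling models. Except with exponentially small probability, a sample of size $n$ from $f$ yields a Poisson process with intensity $n'f$, where $n'=(1-\ep)n$. Hence $R_n(\cG)\leq M(n'\cG)/n'+o(1/n)$. Conversely, the $N$ points of a process with intensity $mf$ form, given $N$, a sample from $f$. If $\|\hat g\|_2\leq1$, then
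\[
\|\sqrt N\hat g-\sqrt{mf}\|_2\leq|\sqrt N-\sqrt m|+\sqrt m\,\|\hat g-\sqrt f\|_2,
\]
and $\E(\sqrt N-\sqrt m)^2\leq\min(1,2m)$. Since $\varphi$ is regularly varying, both limits in part~(a) lie between $\Lambda^-(f)$ and $\Lambda^+(f)$. So (ii) and (iii) imply (a).

The same comparison turns the upper bounds of \citet{KS} into statement~(i) for $d=1$, and into
\begin{equation}
\label{Eq:KS}
G(N)\leq CN^{1/3}\log(e+N)\qquad(d=2).
\end{equation}
By (A1), affine invariance and Chebyshev's inequality, standardising by the mean and covariance of $\ep n$ observations puts the density in $\cC$ with probability $1-O(1/n)$, uniformly over $\cF_d$. Hence, for $d\geq2$, statement~(i) will follow once we show that $M(n\cC)=O(\varphi(n))$.

To construct $f_n^\star$, fix $\ep>0$. By (a) and compactness, $\cC$ is covered by finitely many balls $\cB(f_i,\delta_i/2)$ with $\delta_i<\ep$ and $R_n(\cB(f_i,\delta_i))<\{c_d\Omega(f_i)+\ep\}\rho_n$ for large $n$. Use $\ep n$ observations to standardise. Use $\ep n$ more, with tests between the elements of a fine finite net, to choose $i$ such that the standardised density lies in $\cB(f_i,\delta_i)$. These steps fail with probability $O(1/n)$. Apply a nearly minimax rule for this ball to the remaining observations.

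Project the square root of the result onto the convex set $\{g\geq0:\|g-\sqrt{f_i}\|_2\leq\delta_i\}$, which does not increase the loss, and normalise it. Normalising a vector at angle $\vartheta$ to a unit vector multiplies their squared distance by at most $2/(1+\cos\vartheta)$, and here $\vartheta\leq C\ep$. Finally undo the standardisation. As $\Omega$ is affine invariant, the risk at $f$ is at most
\[
\Bigl\{c_d\sup_{g\in\cB(f,\ep)}\Omega(g)+C\ep\Bigr\}\rho_n
\]
for all $f\in\cF_d$ and $n\geq n(\ep)$. Now let $\ep\to0$ slowly with $n$. Part~(a) implies that $c_d\Omega$ is upper semi-continuous, so (b) follows, and Proposition~\ref{Prop:Iso} gives (c). For $d\geq3$, we have $c_d>0$ by (c) and the lower bound of \citet{KS}. For $d\leq2$, positivity is shown in Section~\ref{Sec:Interior}. \hfill$\Box$

\subsection{A covering lemma}

For a convex function $\psi$ on a set $\Delta$, let $\omega(\Delta)=\inf_\ell\sup_\Delta|\psi-\ell|$, where $\ell$ ranges over affine functions.

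\begin{lem}
\label{Lem:Cover}
Let $\psi$ be convex near a polytope $D\subset\R^k$. Let $q\in\{1,2\}$ and $\theta=k/(k+2q)$, and suppose that $q\theta<1$. Define the \emph{cost} of a finite family of simplices to be $\sum\{|\Delta|\,\omega(\Delta)^q\}^\theta$.
\begin{enumerate}
\item[(a)] $D$ has covers of arbitrarily small mesh and bounded cost.
\item[(b)] For $\ep>0$ there is $\eta>0$ such that every compact $S\subseteq D$ with $|S\cap\{\det\nabla^2\psi>0\}|\leq\eta$ has a cover of cost less than $\ep$. If $S$ is a finite union of polytopes, the cover may be taken to be a partition of $S$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mu$ be the distributional Laplacian of $\psi$, which is a measure dominating its Hessian. Let $E$ be a cube in a grid of side $t$, and let $2E$ be its concentric double. Two applications of the Poincar\'e inequality give an affine $\ell$ with $\int_{2E}|\psi-\ell|\leq Ct^2\mu(2E)$. By convexity, $\sup_E|\psi-\ell|\leq Ct^{-k}\int_{2E}|\psi-\ell|$. Therefore
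\begin{equation}
\label{Eq:UI}
t^{-k}\{|E|\,\omega(E)^q\}^\theta\leq C\{t^{-k}\mu(2E)\}^{q\theta}.
\end{equation}
As step functions, the $t^{-k}\mu(2E)$ are bounded in $L_1$ near $D$. Since $q\theta<1$, the right-hand sides of \eqref{Eq:UI} are uniformly integrable. This proves (a).

Let $e_t(x)$ be $t^{-k}$ times the infimum cost of a partition of the cube containing $x$ into simplices. These functions are also uniformly integrable. Suppose that $\psi$ has a second-order expansion at $x$ with singular Hessian. Cut the cube into $O(j^{k-1})$ columns of width $t/j$ parallel to a null direction, and cut each column into $O(1)$ simplices. Each simplex has volume $O(t^kj^{1-k})$ and $\omega(\Delta)\leq C_xt^2j^{-2}+o(t^2)$. Hence $\limsup_{t\to0}e_t(x)\leq C_xj^{-2q/(k+2q)}$ for every $j$, and so $e_t(x)\to0$.

The union $S_t$ of the cubes that meet $S$ satisfies $|S_t\setminus S|\to0$. Uniform integrability now gives $\limsup_t\int_{S_t}e_t<\ep$ when $\eta$ is small. If $S$ is a finite union of polytopes, then for each cube $E$ meeting $\partial S$ we instead cut $S\cap E$ into a bounded number of simplices. These cubes have total volume tending to zero, so by \eqref{Eq:UI} their cost does too.
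\end{proof}

\subsection{The interior problem and the univariate case}
\label{Sec:Interior}

Let $\Delta$ be a simplex or parallelepiped in any dimension. Suppose that, on $\Delta$, every $\lambda\in\cG\subseteq\cL$ satisfies $|\Delta|\lambda\leq N$ and $|\log\lambda-\ell|\leq\omega$ for a fixed affine $\ell$. By (A3) and (A7),
\begin{equation}
\label{Eq:Crude}
M(\cG;\Delta)\leq C\{1+(N\omega^2)^b\}.
\end{equation}

For the rest of this section $d\leq2$, and costs are taken with $q=2$, so that $\theta=b$. By \eqref{Eq:Crude}, $\gamma_d<\infty$. To see that $\gamma_d>0$, apply Assouad's lemma to $v=\|x\|^2/2+k^{-2}\sum_i\pm\psi(kx-i)$. Here $\psi$ is a fixed smooth bump in $Q$ with small Hessian, and $k\asymp(N\omega^2)^{1/(d+4)}$.

Let $T$ be an invertible affine map. We call the cell $E=T(Q)$ \emph{$\delta$-round} for a convex function $u$, with \emph{amplitude} $\omega>0$, if for some affine $\ell$,
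\[
\sup_Q\bigl|u\circ T-\ell-\omega\|x\|^2/2\bigr|<\delta\omega .
\]
Suppose that this holds for $u=-\log\lambda$ and all $\lambda\in\cG$, with the same $T$, $\ell$ and $\omega$. Suppose also that, on $E$, each such $u$ oscillates by at most $\delta$ and $|E|\lambda\leq N$. Then $\omega$ and the oscillation of $\ell$ are $O(\delta)$, and $\ell$ can be removed by thinning. So for $\delta\leq\delta(\ep)$, the definition of $\gamma_d$ and \eqref{Eq:Crude} give
\begin{equation}
\label{Eq:Sharp}
M(\cG;E)\leq(\gamma_d+\ep)(N\omega^2)^b+C_\ep .
\end{equation}

\begin{lem}
\label{Lem:Round}
Let $\delta,\ep>0$.
\begin{enumerate}
\item[(a)] Let $u$ be convex near a polytope $D$. Then $D$ has a finite partition into simplices of total cost less than $\ep$ and $\delta$-round cells of diameter less than $\ep$, each satisfying $(|E|\omega^2)^b\leq(1+\ep)\int_E(\det\nabla^2u)^{2/(d+4)}$.
\item[(b)] Let $d=2$. There is $J=J(\delta)$ such that every triangle on which $u$ is convex and bounded has a partition into at most $J$ triangles and $\delta$-round cells, in which the triangles have at most half the cost of the original.
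\end{enumerate}
\end{lem}

\begin{proof}
(a) Consider $x$ with $H=\nabla^2u(x)$ non-singular. For almost every such $x$, the cell $x+\omega^{1/2}H^{-1/2}Q$ has the stated properties for all small $\omega$, because $(|E|\omega^2)^b=|E|(\det H)^{2/(d+4)}$. Apply Vitali's theorem, and then apply Lemma~\ref{Lem:Cover}(b) to the remainder.

(b) We may assume that the triangle is a fixed one, that $\omega(\Delta)=1$ and that $|u|\leq1$. Remove a thin border made of six triangles, whose cost is as small as we wish. Near the inner triangle, the possible functions $u$ form a precompact set in the supremum norm. A partition given by (a) for one function retains its roundness and its small cost for all nearby functions. Take a finite subcover.
\end{proof}

The next lemma shows that one hard instance of the interior problem can be reproduced at every larger sample size.

\begin{lem}
\label{Lem:IntLower}
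For small $\ep>0$ there are $s,\omega_*>0$ with the following property. Let $\lambda_0=e^{-u}\in\cL$, and let $E_j=T_j(Q)$, $j=1,\ldots,J$, have disjoint interiors. Put $N_j=\int_{E_j}\lambda_0$ and $\omega_j=(s/N_j)^{1/2}$. Suppose that $\omega_j\leq\omega_*$, that $u$ is smooth on $E_j$ with oscillation at most $\ep$, and that $\nabla^2(u\circ T_j)\succeq(1+\ep)\omega_j\mathrm{Id}$ on $Q$. Then
\[
M\bigl(\{\lambda\in\cL:|\lambda-\lambda_0|\leq\lambda_0\max_j\omega_j\}\bigr)\geq(\gamma_d-C\ep)s^bJ.
\]
\end{lem}

\begin{proof}
\emph{Choice of prior.} Applying \eqref{Eq:Crude} to $2d$ thin slabs, we find a smaller concentric cube $Q'$ such that $M(\cQ(N,\omega,\delta);Q\setminus Q')\leq C+\ep(N\omega^2)^b$ whenever $\omega,\delta\leq1$. Fix a smooth $\chi:Q\to[0,1]$ that equals 1 on $Q'$ and vanishes near $\partial Q$. Let $\delta$ be small, depending on $\chi$ and $\ep$. By (A6), there are $N_*$, $\omega_*\leq\ep^2$ and a finite prior $\pi$ on $\cQ(N_*,\omega_*,\delta)$ such that $B(\pi;Q')\geq(\gamma_d-3\ep)s_*^b$, where $s_*=N_*\omega_*^2$.

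Put $w=v-\|x\|^2/2$ and $g=\chi(e^{-\omega_*w}-1)$, so that $|g|\leq\omega_*$. For $0<\alpha\leq1$, let $Y_t^\alpha$ be a Poisson process on $Q$ with intensity $t\alpha^{-2}(1+\alpha g)$. Write
\[
I_\alpha(t)=I(g;Y_t^\alpha),\qquad e_\alpha(t)=\E\int\Var(g\mid Y_t^\alpha).
\]
With $t_*=(1-\ep)N_*$, the process $Y_{t_*}^1$ is a degradation of the original one. Expanding the square root on $Q'$ therefore gives $t_*e_1(t_*)/4\geq(\gamma_d-C\ep)s_*^b$.

\emph{Changing $\alpha$.} Observe $Y_t^\alpha$ and $Y_{t'}^1$, independent given $g$. By (A8) and a Taylor expansion, both partial derivatives of their joint information with $g$ have the form $\{\frac12+O(\omega_*)\}\E\int\Var(g\mid Y_t^\alpha,Y_{t'}^1)$. This information is thus non-decreasing along the segment from $(t,0)$ to $(0,(1+C\omega_*)t)$. By concavity, $I_\alpha(t)\leq(1+C\omega_*)I_1(t)$, and the same holds with $\alpha$ and 1 exchanged.

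Next, $e_1(t)\leq C(t\omega_*^2)^b/t$. This is trivial if $t\omega_*^2\leq1$, and otherwise follows from (A3) and (A7). Integrating gives $I_1(t_*)\leq Cs_*^b$. With $t_1=(1-\ep)t_*$, concavity now yields
\[
\ep t_*I_\alpha'(t_1)\geq I_\alpha(t_*)-I_\alpha(t_1)\geq\ep t_*I_1'(t_*)-C\omega_*s_*^b .
\]
Since $\omega_*\leq\ep^2$, we obtain, for every $\alpha\in(0,1]$,
\begin{equation}
\label{Eq:Univ}
t_1e_\alpha(t_1)/4\geq(\gamma_d-C\ep)s_*^b .
\end{equation}

\emph{Insertion.} Let $s=e^{-\ep}t_1\omega_*^2$ and $\alpha_j=\omega_j/\omega_*$. On $E_j$, multiply $\lambda_0$ by $(1+\alpha_jg_j)\circ T_j^{-1}$, where the $g_j$ are independent copies of $g$. We can write $\log(1+\alpha_jg)=\omega_j\Psi(x,w(x))$, where $\Psi$ has uniformly bounded derivatives up to order three, $\Psi(x,0)=0$ and $-1-C\delta\leq\partial_w\Psi\leq0$. Since $\nabla^2w\succeq-\mathrm{Id}$, the chain rule (after mollifying $w$) shows that the Hessian of this function is at most
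\[
\omega_j\{1+C_\chi(\delta+\|\nabla w\|)\}\mathrm{Id}.
\]
By (A2), $\nabla w\to0$ uniformly on the support of $\chi$ as $\delta\to0$. So for small $\delta$ the new intensity is log-concave.

In the coordinates of $Q$, the intensity $\lambda_0$ lies between $e^{-\ep}N_j$ and $e^\ep N_j=t_1\alpha_j^{-2}$. The data in $E_j$ are therefore a degradation of $Y_{t_1}^{\alpha_j}$. By \eqref{Eq:Univ}, the Bayes risk on $E_j$ is at least $(1-C\ep)N_j\alpha_j^2e_{\alpha_j}(t_1)/4\geq(\gamma_d-C\ep)s^b$. By independence these risks add.
\end{proof}

We apply the lemma on regions where $\lambda_0$ and $H=\nabla^2u$ are constant up to factors $1+o(1)$. We tile such a region with translates of $E=\{(1+2\ep)\omega\}^{1/2}H^{-1/2}Q$, where $\omega$ solves $\lambda_0|E|\omega^2=s$. If $\omega\to0$ and the tiles are small relative to the regions, the resulting lower bound is
\begin{equation}
\label{Eq:Tile}
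(\gamma_d-C\ep)\int\lambda_0^b\,(\det\nabla^2u)^{2/(d+4)},
\end{equation}
where the integral is over the union of the regions.

\begin{proof}[Proof of (ii) and (iii) for $d=1$]
Choose a compact interval $D$ in the interior of $K$, outside which $f$ has mass less than $\ep^5$. By (i), the two remaining half-lines contribute at most $C\ep n^{1/5}$ to $M(nU)$ when $U$ is small. Partition $D$ finely by Lemma~\ref{Lem:Round}(a), with $u=-\log f$. By (A1), the same partition serves all members of a small $U$. Summing \eqref{Eq:Crude} and \eqref{Eq:Sharp} over the cells and letting $\ep\to0$ gives (ii).

Suppose that $K$ is compact and $u$ is smooth on $K$, with $u''>0$. Then \eqref{Eq:Tile} with $\lambda_0=nf$ gives (iii); the tiles have length of order $n^{-1/5}$. For general $f$, mollify $u$ on a large compact interval, add a small multiple of $x^2$ and normalise. This gives densities $f_k\to f$ of the previous kind, and $\liminf\Omega(f_k)\geq\Omega(f)$ by Fatou's lemma. Finally, $\Lambda^-$ is upper semi-continuous by its definition.
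\end{proof}

\subsection{The planar case}

Gradients below are taken in the interior of the support.

\begin{lem}
\label{Lem:Plane}
Let $d=2$, and let $\cG\subset\cL$ have envelope $e^{A-\|x\|/A}$. Let $k$ be a positive Lipschitz function on the unit circle $S^1$, extended to be positively homogeneous of degree one. Then
\[
\limsup_{n\to\infty}\frac{M(n\cG)}{\varphi(n)}\leq\Bigl(\frac83\Bigr)^{1/3}\gamma_2\Bigl(\int_{S^1}k^{-2}\Bigr)^{1/3}\sup_{f\in\cG}\Bigl(\int k(-\nabla\sqrt f)\Bigr)^{2/3}.
\]
\end{lem}

\begin{proof}
Write $L=\log n$, fix $\ep>0$, and let $\delta$ be small, depending on $\ep$ and $k$. All estimates are uniform over $f=e^{-u}\in\cG$. The level sets of $f$ are convex, so the envelope bounds their perimeters. By the coarea formula, $\int\|\nabla f\|$ and $\int\|\nabla\sqrt f\|$ are bounded.

\emph{Step 1: a partition adapted to $f$.} Let $W=[-w,w]^2$, where $w=4A\log L$. The four half-planes outside $W$ have mass $O(L^{-3})$, so by \eqref{Eq:KS} they contribute $O(n^{1/3})$ to the risk. Let $K_n=W\cap\{f\geq n^{-2}\}$. The mass of $W\setminus K_n$ is negligible, and $|u|\leq CL$ on $K_n$.

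Inscribe polygons in $K_n$ with vertices equally spaced with respect to arc length plus turning angle. Double the number of vertices until it reaches $2^j\asymp n^{1/3}L^{-c}$, where the constant $c$ is chosen below. An arc at stage $i$ has length and turning angle $O(w2^{-i})$, so it lies in a rectangle of area $O(w^38^{-i})$. Thus $K_n$ is cut into $O(2^j)$ triangles with $\sum|\Delta|^{1/3}=O(wL)$, and $2^j$ segments. By \eqref{Eq:KS}, the rectangles containing these segments contribute at most
\[
2^jG(Cnw^38^{-j})=O(n^{1/3}\log^2L).
\]

Shrink each triangle about its centroid by the factor $1-L^{-9}$. The borders removed consist of six triangles each, and by \eqref{Eq:KS} they contribute $O(n^{1/3})$ in total. Cut each shrunken triangle into $\lceil L^{11}\rceil^2$ congruent triangles. By convexity, $u$ oscillates by $O(1/L)$ on each of them, and their total cost is at most $L^C$. After $O(\log L)$ rounds of Lemma~\ref{Lem:Round}(b), we are left with disjoint $\delta$-round cells and with triangles of total cost at most 1. There are at most $2^jL^{C(\delta)}$ cells in all. We choose $c$ so that this number is at most $n^{1/3}/L$.

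\emph{Step 2: summing over round cells.} For a round cell $E=T(Q)$, let $q$ be the approximating quadratic, so that $\det\nabla^2q=\omega^2/|E|^2$. Let $E'=T((1-\ep)Q)$ and $f_E=\sup_Ef$. Discard the cells for which the mean of $\|\nabla u\|$ over $E'$ exceeds $n^{2/3}$. Their total mass is $O(n^{-2/3})$, since $\int f\|\nabla u\|\leq C$.

For small $\delta$, every point of $\nabla q(E')$ is a subgradient of $u$ at an interior point of $E$. By (A2), the sets $\nabla q(E')$ are therefore disjoint up to null sets. Also by (A2), $\sup_{E'}\|\nabla u-\nabla q\|$ is an arbitrarily small multiple of the diameter of $\nabla q(E)$ when $\delta$ is small. As $\nabla q$ is affine, both this diameter and $\sup_E\|\nabla q\|$ are at most $C$ times the mean of $\|\nabla q\|$ over $E'$. Hence $\|\nabla q\|\leq Cn^{2/3}$ on the retained cells, and with $k_\ep=k+\ep$ we have $\int_{E'}k_\ep(\nabla q)\leq(1+\ep)\int_{E'}k_\ep(\nabla u)$. H\"older's inequality gives
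\[
(1-\ep)^2(|E|\omega^2)^{1/3}=\int_{E'}(\det\nabla^2q)^{1/3}\leq\Bigl(\int_{E'}k_\ep(\nabla q)\Bigr)^{2/3}\Bigl(\int_{\nabla q(E')}k_\ep^{-2}\Bigr)^{1/3}.
\]
Multiply by $f_E^{1/3}$, sum over the retained cells, and use H\"older's inequality again. The integral of $k_\ep^{-2}$ over the disc of radius $Cn^{2/3}$ is at most $\frac23L\int_{S^1}k^{-2}+O(1)$, and $\sqrt f\,\nabla u=-2\nabla\sqrt f$. Therefore, for large $n$,
\begin{equation}
\label{Eq:Holder}
\sum_E(f_E|E|\omega^2)^{1/3}\leq(1+C\ep)\Bigl(2\int k(-\nabla\sqrt f)+C\ep\Bigr)^{2/3}\Bigl(\frac{2L}3\int_{S^1}k^{-2}\Bigr)^{1/3}.
\end{equation}

\emph{Step 3: labels.} Discard all cells of area less than $n^{-2}$. Replace each remaining triangle or parallelogram by one inside it, with vertices in $n^{-C}\mathbb Z^2$, that differs from it by $O(1/n)$ in its own affine coordinates. For the cells produced by Lemma~\ref{Lem:Round}, raise $\omega$ to $1/n$ if it is smaller, treating such a cell by \eqref{Eq:Crude}, and round $\ell$ and $\omega$ to precision $n^{-C}$. The other round cells remain $2\delta$-round. Call the resulting list of cells and parameters the \emph{label} $Z$ of $f$. There are at most $\exp(Cn^{1/3})$ labels.

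Functions with a common label have mass $O(n^{-2/3})$ on the part of $W$ not covered by its cells, and on each round cell they agree up to a factor $1+o(1)$. For this subclass, \eqref{Eq:Sharp} bounds the risk on the round cells by $(\gamma_2+C\ep)n^{1/3}$ times the supremum over $\cG$ of the right side of \eqref{Eq:Holder}, plus $O(n^{1/3})$. By Step~1 and \eqref{Eq:Crude}, the risk elsewhere is $O(n^{1/3}\log^2L)=o(\varphi(n))$.

\emph{Step 4: removing the label.} Take a finite prior on $n\cG$. In the notation of (A8), let $\bar\lambda_t^Z=\E(\lambda\mid Y_t,Z)$. Apply (A8) with and without conditioning on $Z$, and use $x\log(x/y)-x+y\geq(\sqrt x-\sqrt y)^2$. This gives
\[
\int_0^1\E h^2(\bar\lambda_t^Z,\bar\lambda_t)\,dt\leq I(\lambda;Y_1)-I(\lambda;Y_1\mid Z)=I(Z;Y_1)\leq Cn^{1/3}.
\]
So $\E h^2(\bar\lambda_t^Z,\bar\lambda_t)=o(\varphi(n))$ for some $t\in[1-\ep,1]$. For a random variable $X\geq0$ with $v=\Var\sqrt X$,
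\[
\E(\sqrt X-\sqrt{\E X})^2\leq v(1+v/\E X)\leq2v.
\]
Hence the risk of $\bar\lambda_t^Z$ is at most $1+o(1)$ times the Bayes risk given $(Y_t,Z)$ on the round cells, and at most twice that Bayes risk elsewhere. Step~3 bounds these Bayes risks, up to a factor $1/t$. The estimator $\bar\lambda_t$ is computed from the thinned data alone. The triangle inequality and (A6) complete the proof on letting $\ep\to0$.
\end{proof}

Taking $\cG=\cC$ and $k=\|\cdot\|$ proves (i) for $d=2$.

\begin{proof}[Proof of Proposition~\ref{Prop:Beta} for $d=2$]
Let $f\in\cP_\delta$ with $\delta\to0$. The convex sets $\{\sqrt f\geq t\}$ converge to $P$ for $0<t<1$, and are eventually empty for $t>1$. By the coarea formula, weak continuity of surface area measures and the envelope in (A1),
\[
\limsup_{\delta\downarrow0}\sup_{f\in\cP_\delta}\int k(-\nabla\sqrt f)\leq\int_{\partial P}k(\nu)\,d\sigma .
\]
Take $k(\nu)=|\nu_z|$ on the normals to the parabolic arc. These normals contribute $\int dy=p$ both to the last integral and to $\int_{S^1}k^{-2}$. Take $k$ small on an extremely short arc around the upward normal, and large elsewhere apart from short transitions. Both integrals are then arbitrarily close to $p$, and Lemma~\ref{Lem:Plane} gives $\beta^+\leq(8/3)^{1/3}\gamma_2$.

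For the lower bound, put $t=z-y^2/2$, $L_0=\frac23\log n$ and $\zeta=L_0+\log t$. Let $f_n=(\zeta_+/L_0)^2\one_P$. This function is log-concave and tends to $\one_P$ in $L_1$. Where $\zeta>0$, write $u=-\log f_n=u_0(t)$. Then $u_0'=-2/(t\zeta)$ and $u_0''=2(1+1/\zeta)/(t^2\zeta)$, so
\[
f_n\det\nabla^2u=f_n\,u_0''\,|u_0'|\geq4L_0^{-2}t^{-3}.
\]
Divide the region $\{|y|\leq\sqrt2-\ep,\ n^{-2/3+\ep}\leq t\leq n^{-\ep}\}$ into boxes of the form $0\leq y-y_0\leq\sqrt{t_0}/L_0$, $0\leq t-t_0\leq t_0/L_0$. Use the affine coordinates $\bigl((y-y_0)/\sqrt{t_0},\,(z-y_0y+y_0^2/2)/t_0\bigr)$. In these coordinates each box is asymptotically a square of side $1/L_0$, on which $f_n$ and $\nabla^2u\sim(2/\zeta)\mathrm{Id}$ are constant up to factors $1+o(1)$. The intensity there is $nf_nt_0^{3/2}\geq\ep^2n^{3\ep/2}$, so the tiles in \eqref{Eq:Tile} and their amplitudes are polynomially small in $n$. Thus, for every $\delta>0$ and large $n$,
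\[
r(n,\delta)\geq(\gamma_2-C\ep)(4n/L_0^2)^{1/3}\iint\frac{dy\,dt}t\geq(\gamma_2-C\ep)\,p\,(4nL_0)^{1/3}.
\]
Hence $\beta^-\geq(8/3)^{1/3}\gamma_2$.
\end{proof}

\subsection{Entropy bounds in three or more dimensions}

Let $\mu_n(f)=\E_f\int_{\R^d\setminus C_n}f$ be the expected mass outside the convex hull.

\begin{lem}
\label{Lem:Entropy}
Let $d\geq3$.
\begin{enumerate}
\item[(a)] The Hellinger $\ep$-bracketing entropy of $\cC$ is at most $C\ep^{-(d-1)}$.
\item[(b)] For $\ep>0$ there is $\eta>0$ such that, for large $n$, the class $\{f\in\cC:\mu_n(f)\leq\eta\rho_n\}$ has a Hellinger $(\ep\rho_n)^{1/2}$-net of entropy at most $\ep n^a$.
\end{enumerate}
\end{lem}

Part~(a) and (A7) prove (i) for $d\geq3$. Part~(b) is used only for Theorem~\ref{Thm:MLE}.

\begin{proof}
(a) Let $\cV$ consist of the functions $v:[0,1]^d\to[0,1]$ that are concave on a compact convex set $K_v$ and vanish elsewhere. Bracket $K_v$ by $K'\subseteq K''$ as in (A3), with $t=\ep^2$. Use (A3) again on $K'$, and the bracket $[0,1]$ on $K''\setminus K'$. This shows that $\cV$ has $L_2$ bracketing entropy at most $C\ep^{-(d-1)}$.

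For $f\in\cC$ write $\sqrt f=e^{A/2-u}$, where $u\geq\|x\|/(2A)$, and let $v_k=(k-u)_+$. Then
\begin{equation}
\label{Eq:Slices}
e^{-u}=\sum_{k\geq1}e^{-k}(e^{\min(v_k,1)}-1).
\end{equation}
After rescaling its argument by $Ck$, the function $v_k/k$ belongs to $\cV$. So $v_k$ can be bracketed to accuracy $\ep e^{k/2}$ with entropy $C(k^{1+d/2}e^{-k/2}/\ep)^{d-1}$. The $k$th term of \eqref{Eq:Slices} is a non-decreasing, $e^{1-k}$-Lipschitz function of $v_k$. Summing the errors and entropies over $k$ proves (a).

\medskip
(b) We first claim that, given $\ep$, there is $J$ such that for large $n$ some set of $\exp(\ep n^a)$ functions approximates each $v\in\cV$ with squared $L_2$ error at most
\begin{equation}
\label{Eq:Wet}
\ep\rho_n+\int_{\{m_{K_v}\leq J/n\}}v^2 .
\end{equation}
Choose $K'\subseteq K_v\subseteq K''$ with $|K''\setminus K'|\leq A'\rho_n$, where $A'$ is so large that this costs entropy at most $\ep n^a/2$. We use the Macbeath region covering of \citet{BL}. Put $D_x=(K''-x)\cap(x-K'')$. By convexity,
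\begin{equation}
\label{Eq:Macbeath}
y\in x+\tfrac12D_x\quad\Longrightarrow\quad\tfrac12D_x\subseteq D_y\subseteq\tfrac32D_x .
\end{equation}
For each $t=2^iJ/n$, $i\geq0$, take a maximal family of points $x$ in the layer $\{t\leq m_{K''}\leq2t\}$ for which the sets $x+D_x/20$ are disjoint. By \eqref{Eq:Macbeath}, the cells $x+D_x/5$ cover the layer, and the sets $x+D_x/2$ have bounded overlap. By (A4) there are at most $Ct^{-a}$ cells.

Call a cell good if $x+\frac25D_x\subseteq K'$. A good cell lies in a polytope with $O(1)$ vertices inside $x+\frac25D_x$. By (A3), $v$ can be approximated there with entropy $C(nt)^b$ and squared error $C(nt)^b/n$. If a cell is not good, pick $y\in(x+\frac25D_x)\setminus K'$. At least half of $y+D_x/10\subseteq x+D_x/2$ lies in $K''\setminus K'$, so there are at most $CA'\rho_n/t$ such cells. On each of them, the bound for $\cV$ gives entropy $C(nt)^a$ and squared error $C(nt)^a/n$. Summed over all layers, the entropy and $n$ times the squared error are both at most
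\[
Cn^a(J^{b-a}+A'J^{a-1}).
\]
Since $b<a<1$, this is at most $\ep n^a/2$ for large $J$. Outside the cells we approximate $v$ by zero, and there $m_{K_v}\leq m_{K''}\leq J/n$. This proves the claim.

In \eqref{Eq:Slices}, treat the terms with $k>k_0$ as in (a), with accuracy $\rho_n^{1/2}e^{k/2}$. For large $k_0$, their entropy and squared error are small multiples of $n^a$ and $\rho_n$. Apply the claim to the terms with $k\leq k_0$. It remains to bound the integral in \eqref{Eq:Wet} for $v=v_k$ and $K_v=\{u\leq k\}$.

By (A4), the points with $v_k\leq\tau$ contribute at most $C_{k,J}\tau^2\rho_n$. Suppose instead that $v_k(x)>\tau$ and $m_{K_v}(x)\leq J/n$. Then $x$ lies in a half-space $H$ with $|K_v\cap H|\leq CJ/n$. Contraction about $x$ by the factor $1/(1+i)$ maps $H\cap\{u\leq k+i\tau\}$ into $H\cap K_v$. Summing over $i$ gives $\int_Hf\leq C_{k,J,\tau}/n$, so the probability that $x\notin C_n$ is bounded below. Also $f(x)\geq e^{-2k}$. Hence such points have total volume at most $C_{k,J,\tau}\mu_n(f)$. Choosing $k_0$, $J$, $\tau$ and $\eta$ in this order proves (b).
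\end{proof}

\subsection{Localisation at the boundary}

Let $d\geq2$, and let $f\in\cL$ have positive integral and closed support $K$. Let $\Gamma$ be the set of points at which $\partial K$ has a second-order expansion, $\kappa>0$ and $f>0$. We first show that only $\Gamma$ matters.

\begin{lem}
\label{Lem:Negligible}
For $\ep>0$ there are a bounded Borel set $\Gamma_\ep\subseteq\Gamma$ and $\eta>0$ with the following property. If $S$ is closed and $\sigma(S\cap\Gamma_\ep)\leq\eta$, then $\limsup_nM(nU;S)/\varphi(n)<\ep$ for some neighbourhood $U$ of $f$.
\end{lem}

\begin{proof}
Call $\sum_D(\int_Df)^a$ the \emph{weight} of a finite family of convex sets $D$. Cover the complement of a large cube $W$ by $2d$ half-spaces of small weight, and let $\Gamma_\ep=\Gamma\cap W$. The set $\partial K\cap W$ is covered by finitely many pieces of $\partial K$, each the graph over a polytope of a function that is convex near that polytope. The graph over a simplex $\Delta$ lies in an open convex set of volume arbitrarily close to $2|\Delta|\omega(\Delta)$. We apply Lemma~\ref{Lem:Cover} with $k=d-1$ and $q=1$, so that $\theta=a$.

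The set $\{f<\tau\}$ is open. By part~(a) of that lemma, any compact subset of $\partial K\cap W\cap\{f<\tau\}$ has an open cover of weight at most $C_W\tau^a$. Fix $\tau$ so that this is small. By part~(b), the compact set $S\cap\partial K\cap W\cap\{f\geq\tau\}$ has an open cover of small weight if $\eta$ is small. Using the latter cover first, and the former on what is left, we obtain an open cover of $S\cap\partial K\cap W$ of small weight.

The rest of $S\cap W$ is compact and misses $\partial K$. Cover it by finitely many closed cubes, each of which is disjoint from $K$, and so has weight zero, or lies in the interior of $K$. For small $U$, the interior cubes contribute $O(n^b)=o(\varphi(n))$, by (A1) and \eqref{Eq:Crude}. By (i), the other sets contribute asymptotically at most $C\varphi(n)$ times their weight, plus a multiple of $\varphi(n)$ that vanishes as $U$ shrinks.
\end{proof}

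Let $T$ be an invertible affine map, let $t>0$, and put $g_0=t^{-1}(f\circ T)\one_{\{z\leq1\}}$. We call the half-space $H=T\{z\leq1\}$ a \emph{$\delta$-cap} of $f$, of \emph{size} $m=t|\det T|$, if $\int|g_0-\one_P|<\delta$, $g_0\leq1+\delta$, and $g_0$ vanishes at distance more than $\delta$ from $P$. Caps $H_j$ are called disjoint if the sets $K\cap H_j$ are disjoint. The next lemma inserts an arbitrary prior for the boundary problem into each of a family of caps.

\begin{lem}
\label{Lem:Glue}
For $\ep>0$ there are $\delta>0$, $c\in[1-\ep,1+\ep]$ and $N_0$, not depending on $f$, with the following property. Let $H_1,\ldots,H_J$ be disjoint $\delta$-caps of $f$, whose sizes satisfy $nm_j\geq N_0$. Let $\cG$ consist of the members of $\cL$ that vanish outside $K$ and are within $C\sum_jm_j$ of $f$ in $L_1$. Then
\[
M(n\cG)\geq\sum_j\{r(cnm_j,\delta)-C\ep\,\varphi(nm_j)\}.
\]
\end{lem}

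\begin{proof}
\emph{A window.} For small $\tau>0$, let
\[
P'=\{(1-\tau)(\tau+\|y\|^2/2)\leq z\leq1\}.
\]
The horizontal sections of $P'$ lie strictly inside those of $P$ when $z<1-\tau$, and strictly contain them when $z>1-\tau$. We have $P'=\Theta(P)$ for an affine map $\Theta$ that preserves $\{z\leq1\}$ and tends to the identity as $\tau\to0$. Let $W$ be an open neighbourhood of $P'\cap\{z\leq1-2\tau\}$ whose closure lies in the interior of $P\cap\{z\leq1-\tau\}$.

The complement of $\Theta^{-1}W$ meets the curved part of $\partial P$ in a set of measure $O(\tau)$. Apply Lemma~\ref{Lem:Negligible} to $\one_P$, choosing first $\tau\leq\ep$ and then $\delta$ small. By (A6), for every large $N$ there is then a finite prior $\pi_N$ on $N\cP_\delta$ with
\begin{equation}
\label{Eq:Window}
B(\pi_N;\Theta^{-1}W)\geq r(N,\delta)-2\ep\varphi(N).
\end{equation}

\emph{Gluing.} Work in the coordinates of one cap, and let $K_0$ be the closed support of $g_0$. Let $\chi(z)\in[0,1]$ be smooth, equal to 1 for $z\leq1-\tau/2$ and equal to 0 for $z\geq1-\tau/3$. Put
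\[
\psi(x)=\min\{0,\ \tau(z-1+\tau/4)-\tau^2\|x\|^2/20\}.
\]
For $g\in\cP_\delta$, let $g'=g\circ\Theta^{-1}$ and define
\[
F=e^\psi(\chi g'+1-\chi).
\]
We claim that $F$ is log-concave on $K_0$ when $\delta$ is small. For $z\leq1-\tau/2$ it equals $e^\psi g'$, and for $z\geq1-\tau/3$ it equals $e^\psi$. The part of $K_0$ in the overlapping slab $1-2\tau/3\leq z\leq1-\tau/4$ lies in a fixed compact subset of the interior of $P'$. There $\phi=\log g'$ is concave, and $|\phi|+\|\nabla\phi\|\to0$ uniformly as $\delta\to0$, by (A1) and (A2). The function $\log\{1+\chi(e^\phi-1)\}$ is smooth in $(z,\phi)$, non-decreasing in $\phi$, and zero when $\phi=0$. By the chain rule (after mollifying $\phi$), its Hessian in $x$ is at most $C_\tau(|\phi|+\|\nabla\phi\|)\mathrm{Id}$. On the slab $\nabla^2\psi=-\tau^2\mathrm{Id}/10$, which proves the claim.

Since $\|x\|^2\leq4$ on $K_0$, we have $F=1$ there for $z\geq1-\tau/20$. Extend $F$ by 1 beyond the cap and return to the original coordinates. This gives a log-concave function $F_j$ on all of $K$. Hence $f\prod_jF_j\in\cG$, for any choice of one $g_j\in\cP_\delta$ per cap.

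\emph{The Bayes risk.} Let $c=(1+\delta)|\det\Theta|$, and draw the intensities $cnm_jg_j$ independently from $\pi_{cnm_j}$. Only the data in $H_j$ depend on $g_j$. In the coordinates of that cap, their intensity is
\[
nm_j\,g_0e^\psi\chi\,g_j'+nm_j\,g_0e^\psi(1-\chi).
\]
This is a degradation of the intensity $(1+\delta)nm_jg_j'$, which is the image under $\Theta$ of $cnm_jg_j$. On $W$ we have $\chi=1$ and $g_0e^\psi/(1+\delta)\geq1-C\tau$. The Bayes risk on the $j$th cap is therefore at least $1-C\tau$ times the left side of \eqref{Eq:Window}, with $N=cnm_j$. Sum over $j$, and use $r(N,\delta)\leq C\varphi(N)$, which follows from (i).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Beta} for $d\geq3$]
Finiteness follows from (i). Fix $\ep$, and take $\delta$, $c$ and $N_0$ from Lemma~\ref{Lem:Glue}. The set $\mathcal N$ of those $N\geq2N_0$ with $r(N,\delta)\geq(\beta^+-\ep)pN^a$ is unbounded.

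There is a cube in $\R^{d-1}$ of which a fraction $1-\ep$ is filled by finitely many disjoint balls with radii $\sqrt2N^{1/(d+1)}$, $N\in\mathcal N$. Indeed, given a packed cube, place a much larger admissible ball in a cube only slightly wider than the ball, and fill the remaining space with copies of the given cube. Each repetition multiplies the unfilled fraction by at most a fixed factor less than 1.

Repeat this packing periodically, scale it by $(cn)^{-1/(d+1)}$, and keep the balls inside $\{\|y\|^2<2\}$. A ball with centre $y_0$ and radius $\sqrt2s$ determines the half-space $\{z\leq\langle y_0,y\rangle-\|y_0\|^2/2+s^2\}$. Its intersection with $P$ is an affine copy of $P$, so it is a $\delta$-cap of $\one_P$ of size $m=s^{d+1}$, and the ball has volume $pm^a$. We obtain disjoint caps with $cnm_j\in\mathcal N$, with $1-2\ep\leq\sum m_j^a\leq1$ for large $n$, and with $\sum m_j\to0$. For every $\delta'>0$, Lemma~\ref{Lem:Glue} now gives $r(n,\delta')\geq(\beta^+-C\ep)pn^a$ for all large $n$. Hence $\beta^-\geq\beta^+$.
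\end{proof}

\begin{proof}[Proof of (ii) and (iii) for $d\geq2$]
Let $x\in\Gamma$ have outer normal $\nu$ and second fundamental form $\Pi$. Identify the tangent space with $\R^{d-1}$, and put
\[
T_s(y,z)=x+s^{1/2}\Pi^{-1/2}y-sz\nu,\qquad H_s=T_s\{z\leq1\}.
\]
As $s\downarrow0$, the convex set $T_s^{-1}(K\cap H_s)$ converges to $P$. On this set the concave function $\log\{f\circ T_s/f(x)\}$ is at most $o(1)$, by upper semi-continuity. It tends to 0 at $(0,1/2)$, because $f$ is continuous along segments in $K$. By concavity it tends to 0 throughout the interior of $P$. So for every $\delta$ and all small $s$, the half-space $H_s$ is a $\delta$-cap of size $m=f(x)s^{(d+1)/2}\kappa(x)^{-1/2}$.

Moreover $\sigma(\partial K\cap H_s)\sim ps^{(d-1)/2}\kappa(x)^{-1/2}$. At Lebesgue points of the integrand of $\Omega$ it follows that
\[
pm^a\sim\int_{\partial K\cap H_s}f^a\kappa^{1/(d+1)}d\sigma .
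\]
Fix $\ep$ and $\delta$, and take $\Gamma_\ep$ and $\eta$ from Lemma~\ref{Lem:Negligible}. Vitali's theorem gives finitely many arbitrarily small $\delta$-caps $H_j$ such that the sets $\partial K\cap H_j$ are disjoint and cover $\Gamma_\ep$ up to measure $\eta$, and
\[
\Bigl|p\sum_jm_j^a-\Omega(f)\Bigr|\leq\ep .
\]
The caps themselves are disjoint. Otherwise some $H_i\cap H_j$ would be an unbounded convex set meeting $K$ in a non-empty bounded set, and so it would meet $\partial K$.

For small $U$, the restriction of any member of $U$ to $H_j$ belongs, after normalisation, to $\cP_\delta$. Hence $M(nU;H_j)\leq r(nm_j,\delta)$. Lemma~\ref{Lem:Negligible} applies to the complement of the interiors of the $H_j$. Since $\varphi(nm)/\varphi(n)\to m^a$, letting $\ep,\delta\to0$ gives $\Lambda^+(f)\leq\beta^+\Omega(f)$.

Conversely, take $\delta$ from Lemma~\ref{Lem:Glue}. We have $\sum m_j\leq(\max m_j)^{1-a}\sum m_j^a$, so the class in that lemma lies in any given $U$ once the caps are small enough. Also $\liminf_Nr(N,\delta)/\varphi(N)\geq p\beta^-$. Letting $\ep\to0$ gives $\Lambda^-(f)\geq\beta^-\Omega(f)$. By Proposition~\ref{Prop:Beta}, this completes the proof of Theorem~\ref{Thm:Main}.
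\end{proof}

\subsection{Proof of Theorem~\ref{Thm:MLE}}

By affine invariance we may assume that $f$ has mean 0 and identity covariance. We may also assume that $\delta$ is so small that $\cB(f,\delta)\subset\cC$. By Theorem~\ref{Thm:Main}(a) and (A6), there are finite priors on $\cB(f,\delta)$ with Bayes risks $B_n\geq\{c_d\Omega(f)-o(1)\}\rho_n$. Let $g$ be drawn from the prior, and put
\[
\bar g=\E(g\mid X_1,\ldots,X_n),\qquad s=\E(\sqrt g\mid X_1,\ldots,X_n),\qquad\bar\mu=\E\mu_n(g).
\]
An estimator $\tilde f_n$ that vanishes outside $C_n$ has average risk
\begin{equation}
\label{Eq:Excess}
B_n+\E\int(\tilde f_n^{1/2}-s)^2\geq B_n+\E\int_{C_n^c}s^2 .
\end{equation}

We first bound $\bar\mu$ from below. Apply (A7) to the union of the nets given by the two parts of Lemma~\ref{Lem:Entropy}. The resulting estimator has risk at most $C\rho_n$ on $\cC$, and at most $C\ep\rho_n$ when $\mu_n(g)\leq\eta(\ep)\rho_n$. By Markov's inequality, $B_n\leq C\ep\rho_n+C\bar\mu/\eta(\ep)$. Taking $\ep$ small gives $\bar\mu\geq c\rho_n$ for large $n$, where $c>0$ depends only on $d$ and $\Omega(f)$.

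Next we bound the Kullback--Leibler risk of $\bar g$, following \citet{YB}. By Lemma~\ref{Lem:Entropy}(a), there are $\exp(Cn^a)$ functions $g^+$ such that each $g\in\cC$ has one with $g\leq g^+$ and $h^2(g,g^+)\leq\rho_n$. The divergence of $g$ from $g^+/\int g^+$ is at most
\[
\int\{g\log(g/g^+)-g+g^+\}\leq3h^2(g,g^+).
\]
Comparison with the uniform mixture of the corresponding product densities gives $I(g;X_1,\ldots,X_{n+1})\leq Cn^a$. The increments in the chain rule for this information are non-increasing, so
\[
\E\int\{g\log(g/\bar g)-g+\bar g\}\leq C\rho_n .
\]
The integrand is non-negative, and $\E\int_{C_n^c}g=\E\int_{C_n^c}\bar g=\bar\mu$. Hence $\E\int_{C_n^c}g\log(g/\bar g)\leq C\rho_n$. By Jensen's inequality and then the Cauchy--Schwarz inequality,
\[
\bar\mu\exp\Bigl(-\frac{C\rho_n}{2\bar\mu}\Bigr)\leq\E\int_{C_n^c}\sqrt{g\bar g}=\E\int_{C_n^c}s\sqrt{\bar g}\leq\Bigl(\bar\mu\,\E\int_{C_n^c}s^2\Bigr)^{1/2}.
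\]
The last term of \eqref{Eq:Excess} is therefore at least $ce^{-C/c}\rho_n$, which proves the first assertion. For the second, take $f$ uniform on an ellipsoid and use Theorem~\ref{Thm:Main}(c). \hfill$\Box$

\end{document}
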